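\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{as}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Closed channels and the electron density]{Closed-channel amplitudes and the asymptotic behavior of the electron density in atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the leading term at infinity of the bound states of $N$-electron atoms and molecules, including fermionic and excited states. Suppose that the total nuclear charge exceeds $N-2$ and that the ions of the system have no eigenvalue in common. We show that, as one electron moves to a large distance $t$, the others converge to an eigenstate of the singly ionized system. The spherically averaged density is asymptotic to $c\,t^{2\nu-2}e^{-2\kappa t}$ with $c>0$, where $\kappa^2$ is the corresponding ionization energy and $\nu$ is the Coulomb exponent. We also give an integral formula for the amplitude, prove that the spectral condition is generic, and obtain the exact exponential rate without it.
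\end{abstract}
\maketitle

\section{Introduction}\label{s1}
The behavior of the electron density far from the nuclei is a basic ingredient of density functional theory. According to the accepted picture, a distant electron leaves the others in an eigenstate of the ion, and its own wave function is a decaying Coulomb wave. For fermions and for excited states this picture has rested on formal arguments. In this paper we prove it under a generic spectral condition, by adapting a method of stationary $N$-body scattering theory to closed channels.

Consider first one electron in the field of nuclei of total charge $Z$. An eigenfunction with energy $-\kappa^2<0$ behaves like
$$t^{\nu-1}e^{-\kappa t}(A(\omega)+o(1)),\qquad \nu=Z/(2\kappa),$$
at the point $t\omega$, where $\omega\in\mathbb S^2$ and $t\to\infty$. This contains two assertions: the limit $A$ exists, and $A\neq0$.

For an $N$-electron eigenfunction $\psi$ with energy $E$ the expected formula is
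\begin{equation}\label{e1.1}
\psi(t\omega,x_2,\dots,x_N)\sim t^{\nu-1}e^{-\kappa t}A(\omega,x_2,\dots,x_N),\qquad \nu=\frac{Z-N+1}{2\kappa}.
\end{equation}
Here $A\ne0$, and $A(\omega,\cdot)$ belongs to the eigenspace of the $(N-1)$-electron ion with energy $E+\kappa^2$. This formula and its consequences for the density go back to Morrell--Parr--Levy \cite{MPL}, Katriel--Davidson \cite{KD}, Levy--Perdew--Sahni \cite{LPS} and Almbladh--von Barth \cite{AvB}. The formal derivation expands $\psi$ in the states of the ion, continuum included, and keeps the slowest term.

Upper bounds for the density were proved in \cite{HH,AHHM}, and \cite{AHHM} has a lower bound of the same form for the ground state of two-electron atoms. Convergence to the ionic state is known for positive ground states, by Lieb--Simon \cite{LS}, Combes and M. and T. Hoffmann-Ostenhof \cite{CHH}, and recently Goto \cite{Go1}. Positivity is not available for excited states or for three or more electrons.

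Without positivity, Froese--Herbst \cite{FH} showed that the decay rate $\kappa$ of $\psi$ in $\R^{3N}$ makes $E+\kappa^2$ a threshold, which may correspond to the removal of any number of electrons. Fournais, M. and T. Hoffmann-Ostenhof and S\o rensen \cite{FHHS} bounded the spherically averaged atomic density from above and below with different exponents. Goto \cite{Go2} has very recently obtained equal exponents for fermionic bound states of atoms. For the ground states of three-electron atoms with large $Z$, the same paper identifies the rate with the one given by the first ionization energy.

We prove \eqref{e1.1} itself, with the power of $t$ and a nonzero limit, for atoms and molecules. In particular, we show that the Froese--Herbst threshold is an eigenvalue of the \emph{singly} ionized system. To our knowledge neither statement was known for general fermionic or excited states.

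Our starting point is Ashida's definition of the amplitude of an open channel in long-range $N$-body problems \cite{As}. He projects a solution onto an eigenfunction of the cluster and treats the result as a solution of a nonhomogeneous one-body equation. The amplitude is then found by pairing with a WKB solution through Green's formula. We do the same at imaginary momentum, where the test solution grows exponentially.

The new difficulty is that closed channels have different exponential sizes, and we do not know beforehand which one dominates. All one-electron amplitudes might vanish, so that the slowest decay would come from several electrons leaving together. We exclude this in two steps. First, the directions of slowest decay fill a whole sphere, so they include directions in which one of the escaping electrons stays behind. Second, the attraction of the remaining ion makes slowest decay in such a direction impossible.

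Section \ref{s2} states the results, and section \ref{s3} collects weighted estimates. In section \ref{s4} we determine the directions of slowest decay. In section \ref{s5} we show that the remaining electrons are in an eigenstate. Section \ref{s6} gives a Mourre estimate at a threshold, which is used in section \ref{s7} to show that only one electron escapes. We construct the amplitude in section \ref{s8} and prove the remaining theorems in section \ref{s9}.

\section{Preliminaries and main results}\label{s2}
Let $\jp\xi:=(1+|\xi|^2)^{1/2}$. Let $\mathcal U$ be the Banach space of real $U_0\in C^1(\R^3)$ with finite norm $\sup(\jp\xi^2|U_0|+\jp\xi^3|\nabla U_0|)$. Given finitely many nuclei $X_l\in\R^3$ with charges $Z_l>0$, and $U_0\in\mathcal U$, we set
$$U(\xi):=-\sum_l\frac{Z_l}{|\xi-X_l|}+U_0(\xi),\qquad Z:=\sum_lZ_l.$$
The usual molecule has $U_0=0$. On $L^2(\R^{3m})$, with no symmetry imposed, we define
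$$H_m:=-\Delta+V_m,\qquad V_m:=\sum_{j=1}^mU(x_j)+\sum_{i<j}\frac1{|x_i-x_j|},$$
and $H_0:=0$ on $\mathbb C$. By the virial theorem a cluster of electrons alone has no bound state. Hence the thresholds of $H_m$ are the eigenvalues of the $H_j$ with $j<m$.

Fix $N\geq2$ and write $H:=H_N$, $V:=V_N$. Let $0\neq\psi\in H^2(\R^{3N})$ satisfy $H\psi=E\psi$. We allow $\psi$ to take values in a finite-dimensional spin space, on which all operators act trivially. We assume that $|\psi(x)|$ is invariant under permutations of the electrons, as it is for fermions and for bosons. The density and its spherical average are
$$\rho(x_1):=N\int_{\R^{3N-3}}|\psi(x_1,z)|^2dz,\qquad \tilde\rho(t):=\int_{\mathbb S^2}\rho(t\omega)d\omega .$$
We put
$$\kappa:=\sup\{\alpha\geq0:e^{\alpha|x|}\psi\in L^2\},\qquad \tau:=E+\kappa^2.$$
We always have $\kappa<\infty$ (Lemma \ref{upper}), and we assume $\kappa>0$. This holds if $E$ is not a threshold \cite{FH}, and also if $E$ is a discrete eigenvalue in the symmetry class of $\psi$ \cite{CT}.

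\begin{as}\label{ass}
One of the following holds.
\begin{itemize}
\item[(a)] $N<Z+2$, and $\tau$ is an eigenvalue of at most one of $H_0,\dots,H_{N-1}$.
\item[(b)] $\tau$ is not an eigenvalue of any of $H_0,\dots,H_{N-2}$.
\end{itemize}
\end{as}
If $N<Z+2$ and all channels are non-threshold channels in the sense of \cite{As}, then (a) holds for every $\psi$.

By a \emph{cutoff} we mean a smooth function with values in $[0,1]$ which is homogeneous of degree zero outside a bounded set. Let $\chi_1(x_1,z)$ be a cutoff supported where $|x_1|$ is large and $|z|\leq|x_1|/2$. We take it equal to $1$ where $|z|\leq|x_1|/4$, outside a bounded set. Set $\mathcal K:=L^2(\mathbb S^2\times\R^{3N-3})$ and $\nu:=(Z-N+1)/(2\kappa)$.

\begin{thm}\label{main}
Under Assumption \ref{ass}, $\tau$ is an eigenvalue of $H_{N-1}$, and the following hold.
\begin{itemize}
\item[(1)] There is a nonzero $A\in L^2(\mathbb S^2;\ker(H_{N-1}-\tau))$ such that
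$$t^{1-\nu}e^{\kappa t}\psi(t\omega,z)\to A(\omega,z)\quad\text{in }\mathcal K\text{ as }t\to\infty.$$
Hence $t^{2-2\nu}e^{2\kappa t}\rho(t\omega)\to N\|A(\omega,\cdot)\|^2$ in $L^1(\mathbb S^2)$, and
$$\tilde\rho(t)=\big(N\|A\|_{\mathcal K}^2+o(1)\big)\,t^{2\nu-2}e^{-2\kappa t}.$$
\item[(2)] For $g\in C^\infty(\mathbb S^2;\ker(H_{N-1}-\tau))$ let $v_g(t\omega,z):=\chi_1t^{-1-\nu}e^{\kappa t}g(\omega,z)$. Then
$$(A,g)_{\mathcal K}=-\frac1{2\kappa}\int\psi\,\overline{(H-E)v_g}\,dx,$$
and the integral converges absolutely.
\end{itemize}
\end{thm}

The next theorem shows that the assumption is generic.

\begin{thm}\label{generic}
Fix the nuclei and let $N<Z+2$. For all $U_0$ in a dense $G_\delta$ subset of $\mathcal U$, every eigenfunction satisfies $\kappa>0$ and Assumption \ref{ass}\,(a). For an atom with $U_0=0$, Assumption \ref{ass}\,(a) holds for all $Z>0$ if $N=2$, and for all but countably many $Z>1$ if $N=3$.
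\end{thm}

Without the assumption we still obtain the exponent. This extends to molecules the equality of the upper and lower exponents found for atoms in \cite{Go2}.

\begin{thm}\label{rate}
For all $N$, $Z$ and $U_0$ we have $\lim_{t\to\infty}t^{-1}\log\tilde\rho(t)=-2\kappa$.
\end{thm}

\begin{rem}
The amplitude inherits the symmetry of $\psi$ in the last $N-1$ electrons, so $\tau$ is a physical level of the ion. We do not claim that it is the lowest level, whose amplitude may vanish, for instance by a selection rule. If Assumption \ref{ass} fails, we prove only Theorem \ref{rate}.
\end{rem}

\section{Weighted estimates}\label{s3}
We keep the notation of section \ref{s2}. Since $V$ is $\Delta$-bounded with relative bound zero, interior elliptic estimates hold uniformly on unit balls. Weighted $L^2$ bounds for $\psi$ therefore carry over to its first and second derivatives, and we use this without comment.

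Let $\chi$ be a cutoff. Let $F$ be real and smooth near $\supp\chi$, with bounded derivatives of orders one to four and Hessian $F''$. We set
\begin{gather*}
\mathcal S_F:=H-E-|\nabla F|^2,\qquad \mathcal A_F:=2\nabla F\cdot\nabla+\Delta F,\\
B_F:=4F''(\nabla F,\nabla F)-\Delta^2F-2\nabla F\cdot\nabla V.
\end{gather*}
The following identity is the usual starting point for Carleman estimates (compare \cite{FH}).

\begin{lem}
Suppose that $u:=e^F\chi\psi$ and $h:=-e^F[\Delta,\chi]\psi$ are in $L^2$. Then $u\in H^2$, $(\mathcal S_F+\mathcal A_F)u=h$, and
\begin{equation}\label{carl}
\|h\|^2=\|\mathcal S_Fu\|^2+\|\mathcal A_Fu\|^2+\int\big(4F''(\nabla u,\nabla\bar u)+B_F|u|^2\big)dx.
\end{equation}
If $w>0$ is bounded and $|\nabla w|\leq Cw$, then
\begin{equation}\label{grad}
\|w\nabla u\|\leq C(1+\sup|\nabla F|)\|wu\|+C\|wh\|.
\end{equation}
\end{lem}
\begin{proof}
The equation follows by conjugation, and $u\in H^2$ by elliptic regularity. For a test function $u$, integration by parts shows that $2\re(\mathcal S_Fu,\mathcal A_Fu)$ equals the integral in \eqref{carl}. By Hardy's inequality both expressions are continuous on $H^2$. For \eqref{grad}, pair the equation with $w^2u$ and take the real part.
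\end{proof}

The sign of the repulsion enters as follows. Suppose that at a given point $\nabla_iF=\nabla p(x_i)$ and $\nabla_jF=\nabla p(x_j)$ for some convex function $p$ on $\R^3$. Then at that point
\begin{equation}\label{rep}
-\nabla F\cdot\nabla|x_i-x_j|^{-1}=\frac{(\nabla p(x_i)-\nabla p(x_j))\cdot(x_i-x_j)}{|x_i-x_j|^3}\geq0.
\end{equation}
Thus weights have to be flattened only near the nuclei. We use a simple variant of the constructions of Graf \cite{Gr} and Derezi\'nski \cite{De}. Fix $0\leq\beta_0\in C_0^\infty((1,3))$ with integral one, and set $\ell_0:=1+2\max|X_l|$. For $\ell\geq\ell_0$ let
$$d_\ell(\xi):=\int\max(|\xi|,s\ell)\beta_0(s)ds,\qquad r_\ell(x):=\Big(\sum_{j=1}^Nd_\ell(x_j)^2\Big)^{1/2}.$$
The function $d_\ell$ is constant for $|\xi|\leq\ell$ and equals $|\xi|$ for $|\xi|\geq3\ell$. The function $r_\ell(x)$ is smooth and jointly convex in $(x,\ell)$, with $r_\ell\geq\max(|x|,\ell)$ and $|\nabla r_\ell|\leq1$. Moreover $r_\ell^2=|x|^2+\sum_j\ell^2p_0(x_j/\ell)$ with $p_0\in C_0^\infty$. Together with \eqref{rep} this gives
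\begin{equation}\label{rl}
0\leq\partial_\ell r_\ell\leq\frac{C\ell}{r_\ell},\qquad
|\partial^n_{x,\ell}r_\ell|\leq\frac{C\ell^{2-n}}{r_\ell}\ \ (2\leq n\leq4),\qquad
-\nabla r_\ell\cdot\nabla V\geq-\frac C{\ell r_\ell}.
\end{equation}
Writing $d_j:=d_\ell(x_j)$, we also have
\begin{equation}\label{conv}
\begin{split}
r_\ell\,r_\ell''(v,v)&=\sum_jd_jd_j''(v_j,v_j)+\min_{\lambda\in\R}\sum_j(\nabla d_j\cdot v_j-\lambda d_j)^2\\
&\geq\min_{\lambda\in\R}\sum_{j:\,|x_j|\geq3\ell}|v_j-\lambda x_j|^2.
\end{split}
\end{equation}

For a group of $m\geq1$ electrons with coordinates $z$ we set $R(z):=(\sum d_{\ell_0}(x_j)^4)^{1/4}$, the sum running over the group. Then $R\geq1$ is convex and comparable to $\jp z$, and
\begin{equation}\label{R}
|\partial^nR|\leq CR^{1-n}\ \ (n\leq4),\qquad-\nabla R\cdot\nabla V_m\geq-CR^{-2}.
\end{equation}

\begin{lem}\label{upper}
We have $\kappa<\infty$, and $e^{\kappa|x|-C|x|^{1/3}}\psi\in L^2$ for some $C$.
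\end{lem}
\begin{proof}
Form $R$ with all $N$ electrons, and put $\ell(x):=\ell_0R^{2/3}$ and $r:=r_{\ell(x)}(x)$. Then $r=|x|+O(\jp x^{1/3})$, and $|\nabla r|\to1$ at infinity. Joint convexity, \eqref{rl} and \eqref{R} give
$$r''\geq-Cr^{-5/3},\qquad-\nabla r\cdot\nabla V\geq-Cr^{-5/3},\qquad|\partial^nr|\leq Cr^{(1-2n)/3}\ \ (2\leq n\leq4).$$
Let $\min(1,\kappa/2)\leq\alpha<\kappa$ and $F=f(r):=\alpha(r-3Mr^{1/3})$. If $L$ is large in terms of $M$, then on $\{r\geq L\}$ we have $\alpha/2\leq f'\leq\alpha$ and
$$F''\geq-C\alpha r^{-5/3},\qquad B_F\geq\alpha^3(cM-C)r^{-5/3},$$
with $c,C>0$ independent of $\alpha$ and $M$. Fix $M$ large, and take $\chi=0$ for $r\leq L$ and $\chi=1$ for $r\geq L+1$. By \eqref{carl} and \eqref{grad},
$$\|r^{-5/6}e^{f(r)-f(L+1)}\chi\psi\|\leq C$$
uniformly in $\alpha$.

If $\kappa=\infty$, this forces $\psi=0$ for $r>L+1$. Unique continuation in the connected complement of the singularities of $V$ then gives $\psi=0$. Thus $\kappa<\infty$, and we let $\alpha\uparrow\kappa$.
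\end{proof}

\section{Directions of slowest decay}\label{s4}
In this section we locate the directions in which the rate $\kappa$ is attained. Let $\Gamma$ be the set of $\omega\in\mathbb S^{3N-1}$ such that $e^{\alpha|x|}\psi\notin L^2(\mathcal C)$ for every $\alpha>\kappa$ and every open cone $\mathcal C\ni\omega$. This set is closed and permutation invariant, and by compactness it is not empty.

Let $k$ be the largest number of nonzero components $\omega_j\in\R^3$ of a point of $\Gamma$. We write
$$m:=N-k,\qquad y:=(x_1,\dots,x_k),\qquad z:=(x_{k+1},\dots,x_N),\qquad t:=|y|.$$
Let $S_j:=\{\omega\in\mathbb S^{3N-1}:\omega_i=0\text{ for }i>j\}$. Its regular part $S_j'$ consists of the points whose first $j$ components are nonzero and distinct. By the choice of $k$, near any point whose first $k$ components are nonzero, $\Gamma$ is contained in $S_k$.

\begin{pro}\label{sphere}
We have $S_k\subset\Gamma$.
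\end{pro}

The proof rests on an estimate which we shall also need in the next section. We treat three cases together. In each of them $\Omega$ is a compact set of directions and $G$ is a convex function.
\begin{itemize}
\item[(I)] $\Omega=\{\omega\}$. Among the points of $\Gamma$ whose first $k$ components are nonzero, $\omega$ minimizes the size of $\mathcal P:=\{(i,j):i<j\leq k,\ \omega_i=\omega_j\}$, and $\mathcal P\neq\emptyset$. We set $G:=\omega\cdot x+\sum_{\mathcal P}\jp{x_i-x_j}$.
\item[(II)] $\Omega=\{\omega\}\subset\Gamma\cap S_k'$. For some $\omega'\in S_k\setminus\{\pm\omega\}$, the function $G:=\omega'\cdot x$ restricted to $\Gamma$ has a strict local maximum at $\omega$.
\item[(III)] If $k=1$, then $\Omega:=S_1$ and $\omega_0:=0$. If $k\geq2$, then $\Omega:=\{\omega_0\}$ for a fixed $\omega_0\in S_k'$. We set $G:=\omega_0\cdot x+R(z)-R(z)^{1/2}$, omitting the last two terms if $m=0$.
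\end{itemize}
Let $G_\infty(x):=\lim_{s\to\infty}G(sx)/s$. In each case $G_\infty$ has a constant value $G_*$ on $\Omega$, and $G_\infty<G_*$ at all points of $\Gamma\setminus\Omega$ near $\Omega$.

For small $\epsilon,\eta_0>0$ put $\kappa_0:=\kappa-\epsilon G_*$. Let $\mathcal F$ be the set of smooth $f$ on $[0,\infty)$ with
$$f(0)=0,\qquad\kappa/2\leq f'\leq\kappa_0+\eta_0,\qquad|f^{(n)}(r)|\leq\eta_0r^{1-n}\ \ (2\leq n\leq4).$$

\begin{lem}\label{barrier}
Let $\chi$ be a cutoff supported far from the origin in a sufficiently thin conic neighborhood of $\Omega$. Suppose that $\chi=1$ in a smaller conic neighborhood outside a bounded set. Then there are $\epsilon,\eta_0,\ell,L,C>0$ such that $\epsilon|G_\infty|\le\kappa|x|/4$,
\begin{equation}\label{source}
e^{(\kappa_0+\eta_0)|x|+\epsilon G}[\Delta,\chi]\psi\in L^2,
\end{equation}
and the following holds. If $f\in\mathcal F$ and $u:=e^{f(r_\ell)+\epsilon G}\chi\psi\in L^2$, then
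\begin{align}
\|r_\ell^{-1/2}u\|&\leq C&&\text{in cases (I) and (II)},\label{b12}\\
\|R^{-3/4}u\|&\leq C+C\|1_{\{R\leq L\}}u\|&&\text{in case (III) with }m\geq1.\label{b3}
\end{align}
\end{lem}
\begin{proof}
The directions of $\supp\nabla\chi$ at infinity form a compact set $\Sigma$ disjoint from $\Omega$. Near $\Sigma\cap\Gamma$ we have $G_\infty\leq G_*-2c_1$ with $c_1>0$. On the rest of $\Sigma$, $\psi$ decays at a rate strictly larger than $\kappa$. Hence \eqref{source} holds if $\epsilon$ is small and $\eta_0\leq c_1\epsilon$. We fix such an $\epsilon$.

Write $r:=r_\ell$ and $F:=f(r)+\epsilon G$. Since $F''\geq f'r''+\epsilon G''-\eta_0/r$, the estimates \eqref{carl}, \eqref{grad} and \eqref{rl} give
\begin{equation}\label{b0}
\int\Big(2\kappa\,r''(\nabla F,\nabla F)+D_G-C_1\frac{\eta_0+\ell^{-1}}r\Big)|u|^2dx\leq C.
\end{equation}
Here $C_1$ is independent of $\eta_0$, $\ell$ and $f$, and
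$$D_G:=\epsilon\big(4G''(\nabla F,\nabla F)-\Delta^2G-2\nabla G\cdot\nabla V\big).$$
On $\supp\chi$ the first $k$ electrons are at distance at least $c|x|$ from the nuclei and from all other electrons, except for the pairs in $\mathcal P$ in case (I). The corresponding forces are $O(|x|^{-2})$.

Suppose that at a point $x$ with $|x|$ large there is a unit vector $e$ such that
\begin{equation}\label{evec}
e_j=0\text{ whenever }|x_j|<3\ell,\qquad e\cdot\nabla G\geq c_0,\qquad|e\cdot x|\leq\delta|x|.
\end{equation}
Here $c_0>0$ depends only on $G$ and $\Omega$, and $\delta$ is small when the cone is thin. For $|x_j|\geq3\ell$ we have $\nabla_jF=f'x_j/r+\epsilon\nabla_jG$. Thus \eqref{conv} yields
$$r\,r''(\nabla F,\nabla F)\geq\epsilon^2(c_0-C\delta)^2\geq\epsilon^2c_0^2/4.$$
We fix $\eta_0$ and $\ell$ with $C_1(\eta_0+\ell^{-1})\leq\kappa\epsilon^2c_0^2/4$. At such a point the bracket in \eqref{b0} is then at least $c/r+D_G$.

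In case (II), \eqref{evec} holds with $e$ parallel to $\omega'-(\omega'\cdot\omega)\omega$, and $D_G\geq-C|x|^{-2}$.

In case (I), \eqref{rep} applies to $G$ and $(i,j)\in\mathcal P$, with $p(\xi)=\omega_i\cdot\xi+\sum_{l:\,\omega_l=\omega_i}\jp{\xi-x_l}$. Since $\Delta^2\jp\xi=-15\jp\xi^{-7}$ in $\R^3$, we obtain
$$D_G\geq60\epsilon\sum_{\mathcal P}\jp{x_i-x_j}^{-7}-C|x|^{-2}.$$
If $|x_i-x_j|\leq1$ for all pairs in $\mathcal P$, then $D_G\geq c$ for large $|x|$. Otherwise let $x^c$ be the component of $x$ orthogonal to the subspace $\{x_i=x_j\text{ for }(i,j)\in\mathcal P\}$. Then
$$x^c\cdot\nabla G=\sum_{\mathcal P}|x_i-x_j|^2/\jp{x_i-x_j}\geq c_0|x^c|,$$
so \eqref{evec} holds with $e=x^c/|x^c|$.

In both cases the bracket in \eqref{b0} is at least $c/r$ outside a bounded set. A bounded set contributes a constant independent of $f$, and \eqref{b12} follows.

In case (III) we have $G''\geq\frac14R^{-3/2}\nabla R\otimes\nabla R$. Also $\nabla R\cdot\nabla F\geq\epsilon|\nabla R|^2/2$, because $\nabla R\cdot\nabla r\geq0$. By \eqref{R}, $D_G$ is bounded below, and $D_G\geq cR^{-3/2}$ on $\{R\geq L\}$ if $L$ is large. On that set \eqref{evec} holds with $e$ the radial unit vector of the largest component of $z$. This proves \eqref{b3}.
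\end{proof}

For $\kappa/2<\alpha\leq\kappa_0+\eta_0$ and $s\geq1$ define $f_s$ by
\begin{equation}\label{fs}
f_s(0)=0,\qquad f_s'(r)=\kappa/2+(\alpha-\kappa/2)(1+r/s)^{-\eta'}.
\end{equation}
If $\eta'>0$ is small, then $f_s\in\mathcal F$ for all $s$, and the corresponding $u$ is in $L^2$. As $s\to\infty$ we have $f_s(r)\uparrow\alpha r$.

\begin{proof}[Proof of Proposition \ref{sphere}]
In case (I) or (II), apply \eqref{b12} to $f_s$ with $\alpha=\kappa_0+\eta_0$, and let $s\to\infty$. Since $\alpha+\epsilon G_*>\kappa$, we get $\omega\notin\Gamma$, which is absurd. Thus neither case occurs.

The exclusion of (I) means that $\Gamma\cap S_k'\neq\emptyset$. The set $S_k'$ is connected, since its complement in $S_k$ has codimension at least three. Suppose that $S_k'\not\subset\Gamma$. Then there is $\omega''\in S_k'\setminus\Gamma$ close to a boundary point of $\Gamma\cap S_k'$ in $S_k'$. A nearest point $\omega\in\Gamma\cap S_k$ to $\omega''$ lies in $S_k'$. It is the unique nearest point to the midpoint $\omega'$ of the short arc from $\omega$ to $\omega''$. This is case (II). Hence $S_k'\subset\Gamma$, and we take the closure.
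\end{proof}

\section{The state of the remaining electrons}\label{s5}
In this section $\Omega,\omega_0,\chi,\epsilon,\eta_0$ and $\kappa_0=\kappa-\epsilon|\omega_0|$ are those of case (III). Let $\Pi$ be the orthogonal projection onto $\ker(H_m-\tau)$, acting in the variable $z$. Let $\Phi(\eta)$ be the family of functions
\begin{equation}\label{phi}
\varphi(t)=-\eta_1t+\eta_2\int_0^t(1+t'/s)^{-3/2}dt',\qquad0\leq\eta_1,\eta_2\leq\eta,\quad s\geq1.
\end{equation}

\begin{pro}\label{ion}
For $\sigma\in\R$ and $\delta>0$ there are $\eta,C>0$ with the following property. If $\varphi\in\Phi(\eta)$ and $\eta_1>0$, then $u:=t^\sigma e^{\kappa_0t+\varphi(t)+\epsilon\omega_0\cdot x}\chi\psi$ is in $L^2$ and satisfies
\begin{gather}
\|\jp zu\|\leq C\|u\|+C,\label{tight}\\
\|(1-\Pi)u\|+\|\nabla_yu\|\leq\delta\|u\|+C.\label{dom}
\end{gather}
Moreover, $\tau$ is an eigenvalue of $H_m$.
\end{pro}
\begin{proof}
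The definition of $\kappa$ gives $u\in L^2$. For \eqref{tight} we may assume $m\geq1$. Apply \eqref{b3} to the functions \eqref{fs} with $\alpha<\kappa_0$. On $\{R\leq L\}$ the exponent is at most $(\alpha+\epsilon|\omega_0|)|x|+C$, so the right-hand side stays bounded as $s\to\infty$. Therefore $e^{\alpha r_\ell+\epsilon G}\chi\psi\in L^2$ for all $\alpha<\kappa_0$.

We may thus use \eqref{b3} with $f(r)=\kappa_0r+\varphi(r)+\sigma\log(1+r/t_*)$, which is in $\mathcal F$ for large $t_*$ and small $\eta$. We have $f(t)\leq f(r_\ell)$ everywhere, and $f(r_\ell)\leq f(t)+C$ on $\{R\leq L\}$. Since $\jp z\leq CR^{-3/4}e^{\epsilon(R-\sqrt R)}$, we obtain \eqref{tight}, with a constant that is uniform for small $\eta$.

We call a function \emph{small} if its norm is at most $C\eta^{1/2}\|u\|+C_\eta$, with $C$ independent of $\eta$. For example, $t^{-1/2}u$ is small. Apply \eqref{carl} with
$$F:=(\sigma+\tfrac12)\log t+\kappa_0t+\varphi(t)+\epsilon\omega_0\cdot x,\qquad e^F\chi\psi=t^{1/2}u.$$
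The norm of $h$ is bounded by \eqref{source}. Let $P$ be the projection of $\R^{3k}$ onto $y^\perp$. The weight depends only on $y$. For large $t$ we have $F''\geq cP/t-C\eta/t-C/t^2$ and $\partial_tF\geq c$. Moreover $P\nabla F=\epsilon P\omega_0$, and $|\nabla F\cdot\nabla V|+|\Delta^2F|\leq Ct^{-2}$ on $\supp\chi$. With \eqref{grad} we conclude that
$$\mathcal A_F(t^{1/2}u),\qquad P\nabla_yu,\qquad|P\omega_0|u$$
are small. Hence $\nabla_yu$ is small.

On $\supp\chi$ we have $|\nabla F|^2-\kappa^2=O(\eta+t^{-1}+|P\omega_0|)$ and $V-V_m(z)=O(t^{-1})$. The equation for $u$ then shows that $(-\Delta_y+H_m-\tau)u$ is small. Pairing it with $\operatorname{sgn}(H_m-\tau)u$, we find
$$\||H_m-\tau|^{1/2}u\|^2\leq C\eta^{1/2}\|u\|^2+C_\eta.$$
For $\lambda>0$ let $E_\lambda$ be the spectral projection of $H_m$ for $(\tau-\lambda,\tau+\lambda)\setminus\{\tau\}$. Then
$$\|(1-\Pi)u\|\leq\lambda^{-1/2}\||H_m-\tau|^{1/2}u\|+\|E_\lambda\jp z^{-1}\|\,\|\jp zu\|.$$
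The operator $E_1\jp z^{-1}$ is compact on $L^2(\R^{3m})$, and $E_\lambda\to0$ strongly as $\lambda\to0$. Hence $\|E_\lambda\jp z^{-1}\|\to0$. Choosing first $\lambda$ and then $\eta$ gives \eqref{dom}.

If $\Pi=0$, then \eqref{dom} with $\sigma=0$ and $\delta=1/2$ bounds $\|u\|$ uniformly. Take $\eta_2=\eta$, and let $\eta_1\to0$ and $s\to\infty$. We get $e^{(\kappa_0+\eta)t+\epsilon\omega_0\cdot x}\chi\psi\in L^2$. This contradicts $\Omega\subset\Gamma$.
\end{proof}

\section{A Mourre estimate at a threshold}\label{s6}
In this section we assume
\begin{equation}\label{hyp}
m<Z,\qquad\tau\text{ is not an eigenvalue of }H_j\text{ for }j<m\text{ or }j=m+1.
\end{equation}
We derive a positive commutator estimate for $H_{m+1}$ at its threshold $\tau$. That an attractive long-range tail gives positivity at a threshold is known from Fournais--Skibsted \cite{FS} for one particle. Two-cluster thresholds are studied by Skibsted--Wang \cite{SW}.

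Let $K=-\Delta+W$, where $W$ is a sum of some of the terms of $V$. Let $T$ be a bounded operator with $T^*=-T$. For $u\in H^2$ we set
\begin{align*}
\mathcal M_K(u)&:=2\|\nabla u\|^2-(u,(x\cdot\nabla W)u),\\
\mathcal Q_{K,T}(u)&:=\mathcal M_K(u)-\tfrac43(u,(K-\tau)u)+2\re((K-\tau)u,Tu).
\end{align*}
By Hardy's inequality $\mathcal M_K$ is bounded on $H^1$. With $D:=(x\cdot\nabla+\nabla\cdot x)/2$ we have $\mathcal M_K(u)=2\re((K-\tau)u,Du)$ whenever $Du\in L^2$.

We use the Mourre estimate \cite{PSS,FH2} and the exponential decay of non-threshold eigenfunctions \cite{FH} in the following form.
\begin{itemize}
\item[(M1)] For each $\delta>0$ there is $C$ such that $\mathcal M_K(u)\geq-\delta\|u\|^2-C\|(K-\lambda)u\|^2$ for all $\lambda\leq\tau$.
\item[(M2)] If $\tau$ is not a threshold of $K$, then $\ker(K-\tau)$ is finite-dimensional and consists of exponentially decaying functions. On its orthogonal complement, $\mathcal M_K(u)\geq c\|u\|^2-C\|(K-\tau)u\|^2$ with $c>0$.
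\end{itemize}
These follow from the usual spectrally localized statements by the Cauchy--Schwarz inequality. Uniformity in (M1) follows by compactness for bounded $\lambda$, and is trivial for $\lambda\leq\inf\sigma(K)-1$.

\begin{lem}\label{free}
Suppose that $\mathcal Q_{K,T}(u)\geq\mathcal N(u)-C\|(K-\tau)u\|^2$, where $\mathcal N\geq0$ is a quadratic form bounded on $H^1$. Let $\tilde K:=K-\Delta_y$ with an additional variable $y$. Then for some $c,C'>0$,
$$\mathcal Q_{\tilde K,T}(u)\geq c\int\mathcal N(u(y,\cdot))dy+c\|\nabla_yu\|^2-C'\|(\tilde K-\tau)u\|^2.$$
\end{lem}
\begin{proof}
The Fourier transform replaces $-\Delta_y$ by a number $e\geq0$. The fiber of the left-hand side is $\mathcal Q_{K,T}(u)+\frac23e\|u\|^2$. For $e\leq e_0$ with $e_0$ small, the claim follows from
$$\|(K-\tau)u\|^2\leq2\|(K+e-\tau)u\|^2+2e^2\|u\|^2.$$
For $e\geq e_0$, (M1) shows that the fiber is at least $e\|u\|^2-C\|(K+e-\tau)u\|^2$. It remains to note that $\mathcal N(u)\leq C\|u\|^2+C\|(K+e-\tau)u\|^2$.
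\end{proof}

For the rest of this section $z\in\R^{3(m+1)}$ and $K:=H_{m+1}$. We set
$$\partial:=\jp z^{-1}z\cdot\nabla_z,\qquad\mathcal N(u):=\|\jp z^{-1/2}u\|^2+\|\partial u\|^2.$$

\begin{pro}\label{mourre}
There are $c,C>0$ and a bounded operator $T=-T^*$ such that
$$\mathcal Q_{K,T}(u)\geq c\,\mathcal N(u)-C\|(K-\tau)u\|^2.$$
Moreover, $\|[T,q]\|\leq C\|\nabla q\|_\infty$ for all bounded Lipschitz functions $q$.
\end{pro}
\begin{proof}
(i) We first separate one electron. On $L^2(\R^{3m})$, with variable $\zeta$, let $T_0:=-(D\Pi+\Pi D)$. By (M2), $\jp\zeta T_0\jp\zeta$ is bounded. Since $(H_m-\tau)\Pi=0$, we have
$$\mathcal M_{H_m}(u)+2\re((H_m-\tau)u,T_0u)=\mathcal M_{H_m}((1-\Pi)u).$$
Hence (M2) gives $\mathcal Q_{H_m,T_0}(u)\geq c\|(1-\Pi)u\|^2-C\|(H_m-\tau)u\|^2$. For $m=0$ we have $\tau=0$, $\Pi=1$ and $T_0=0$, and this is trivial.

Write $z=(x_j,\zeta)$ and $K_j:=H_m-\Delta_{x_j}$. Let $T_j$ and $\Pi_j$ denote $T_0$ and $\Pi$ acting in $\zeta$. We have
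$$\|\partial u\|\leq\|\nabla_ju\|+\|\nabla(1-\Pi_j)u\|+C\|\jp{x_j}^{-1}u\|,$$
and the middle term is at most $C\|(1-\Pi_j)u\|+C\|(K_j-\tau)u\|$. Lemma \ref{free} therefore yields
\begin{equation}\label{one}
\mathcal Q_{K_j,T_j}(u)\geq c\|(1-\Pi_j)u\|^2+c\|\partial u\|^2-C\|(K_j-\tau)u\|^2-C\|\jp{x_j}^{-1}u\|^2.
\end{equation}

(ii) Next we localize. Choose cutoffs $\Theta_b$, indexed by $b\subset\{1,\dots,m+1\}$, with $\sum\Theta_b^2=1$ and $\Theta_\emptyset\in C_0^\infty$. For $b\neq\emptyset$ we require that on $\supp\Theta_b$ the electrons in $b$ are at distance at least $c\jp z$ from the origin, the nuclei and the electrons outside $b$. Then $\jp\zeta\geq c\jp z$ on $\supp\nabla\Theta_{\{j\}}$, since only $\Theta_{\{j\}}$ is nonzero far out in a cone around $\{\zeta=0\}$.

Write $K=K_b+I_b$. Here $I_b$ consists of the $U(x_j)$ with $j\in b$ and the repulsions between $b$ and its complement. Put $T_b:=T_j$ if $b=\{j\}$, and $T_b:=0$ otherwise. We define
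$$T:=\sum_b\Theta_bT_b\Theta_b.$$
The commutator bound follows from $[T_j,q]=[T_j,q-q|_{\zeta=0}]$. The operator $\jp z^{-1}T\jp z$ is bounded, because $T_j$ commutes with $\jp{x_j}$.

Let $u_b:=\Theta_bu$ and $\mathcal E:=\|(K-\tau)u\|^2+\|\jp z^{-1}u\|^2$. As in \eqref{grad}, $\|\jp z^{-1}\nabla u\|^2\leq C\mathcal E$. Thus for $b\ne\emptyset$ the function
$$(K_b-\tau)u_b=\Theta_b(K-\tau)u-[\Delta,\Theta_b]u-I_bu_b$$
has squared norm $O(\mathcal E)$. On $\supp\Theta_b$ we have $I_b=O(\jp z^{-1})$ and $-z\cdot\nabla I_b=I_b+O(\jp z^{-2})$. For $b=\{j\}$ we also have
\begin{equation}\label{Ib}
I_b=-(Z-m)|x_j|^{-1}+O(\jp\zeta\jp z^{-2}).
\end{equation}
It follows that $\re([\Delta,\Theta_b]u+I_bu_b,T_bu_b)=O(\mathcal E)$. Indeed, the first term of \eqref{Ib} commutes with $T_b$ and contributes zero. In the other terms we use the boundedness of $\jp\zeta T_b$. The IMS localization formula now gives
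$$\mathcal Q_{K,T}(u)=\sum_{b\neq\emptyset}\big\{\mathcal Q_{K_b,T_b}(u_b)-\tfrac13(u_b,I_bu_b)\big\}+O(\mathcal E).$$

If $|b|\geq2$, then by \eqref{hyp} $\tau$ is neither a threshold nor an eigenvalue of $K_b$. By (M2) the summand is at least $c\|u_b\|_{H^1}^2-C\mathcal E$. If $b=\{j\}$, splitting $u_b$ by $\Pi_j$ gives
$$\int\jp\zeta\jp z^{-2}|u_b|^2dz\leq C\mathcal E+C\mathcal E^{1/2}\|(1-\Pi_j)u_b\|.$$
By \eqref{one}, \eqref{Ib} and $Z>m$, this summand is at least $c\,\mathcal N(u_b)-C\mathcal E$. Altogether,
\begin{equation}\label{pre}
\mathcal Q_{K,T}(u)\geq c\,\mathcal N(u)-C\|(K-\tau)u\|^2-C\|\jp z^{-1}u\|^2.
\end{equation}

(iii) It remains to prove that for every $\delta>0$,
$$\|\jp z^{-1}u\|^2\leq\delta\mathcal N(u)+C_\delta\|(K-\tau)u\|^2.$$
If this fails, there are $u_i$ with $\|\jp z^{-1}u_i\|=1$, $\mathcal N(u_i)\leq C$ and $(K-\tau)u_i\to0$. A subsequence converges in $H^1_{\rm loc}$ to some $\phi$ with $\mathcal N(\phi)<\infty$ and $(K-\tau)\phi=0$. The bound on $\|\jp z^{-1/2}u_i\|$ ensures that $\phi\neq0$. We show that $\phi\in L^2$, which contradicts \eqref{hyp}.

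Let $w_s:=(\jp z^{-1}+s^{-1})^{-1/2}$ and $w:=w_s\beta(\jp z/s')$, where $\beta\in C_0^\infty(\R)$ equals $1$ near $0$. A prime on $w$ denotes the derivative with respect to $\jp z$. For $u:=w\phi$ we have
$$(K-\tau)u=-2w'\partial\phi-(\Delta w)\phi,\qquad\jp z|w'|+\jp z^2|\Delta w|\leq Cw_s.$$
Put $X_s:=\|w_s\partial\phi\|$, which is finite. Since $w_s\leq\jp z^{1/2}$, the norms $\|\jp z^{-1}w_s\phi\|$ and $\|(K-\tau)u\|$ are bounded uniformly in $s$ and $s'$. Moreover $\|\jp z(K-\tau)u\|\leq C(X_s+1)$. Using $Du=\jp zw\,\partial\phi+O(w_s)\phi$ and the boundedness of $\jp z^{-1}T\jp z$, we obtain
$$\mathcal Q_{K,T}(u)\leq-4\int\jp zww'|\partial\phi|^2dz+C(X_s+1).$$
As $s'\to\infty$ the integral has a nonnegative limit, by dominated convergence and $w_s'\geq0$. Thus \eqref{pre} gives
$$\|\jp z^{-1/2}w_s\phi\|^2+X_s^2\leq C(X_s+1).$$
Letting $s\to\infty$ we find $\phi\in L^2$.
\end{proof}

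\section{The number of escaping electrons}\label{s7}
We now combine sections \ref{s4}--\ref{s6}. The main part of the weight below is $\kappa(|x|+\omega\cdot x)/2$. It plays the role of the Gaussian weight in parabolic unique continuation (compare Poon \cite{Po}).

\begin{pro}\label{k1}
Under Assumption \ref{ass} we have $k=1$.
\end{pro}
\begin{proof}
By Proposition \ref{ion}, $\tau$ is an eigenvalue of $H_m$ with $m=N-k$. This settles case (b). Assume (a), and suppose that $k\geq2$. Then \eqref{hyp} holds. Take $\omega\in S_{k-1}'$. By Proposition \ref{sphere} we have $\omega\in\Gamma$, and we shall contradict this.

In this proof $y$ denotes the first $k-1$ electrons and $z$ the other $m+1$. We write $K:=-\Delta_y+H_{m+1}$ and $H=K+I$. Proposition \ref{mourre} and Lemma \ref{free} give
\begin{equation}\label{full}
\begin{gathered}
\mathcal Q_{K,T}(v)\geq c\,\tilde{\mathcal N}(v)-C\|(K-\tau)v\|^2,\\
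\tilde{\mathcal N}(v):=\|\jp z^{-1/2}v\|^2+\|\partial v\|^2+\|\nabla_yv\|^2.
\end{gathered}
\end{equation}

Let $r:=|x|$, and let $\vartheta$ be the angle between $x$ and $\omega$. Take a cutoff $\chi$ supported in $\{\vartheta\leq\delta,\ r\geq r_0\}$ and equal to $1$ on $\{\vartheta\leq\delta/2,\ r\geq2r_0\}$. On its support $I=O(r^{-1})$ and $\nabla I=O(r^{-2})$. Define
\begin{gather*}
F:=\tfrac\kappa2\,\omega\cdot x+f(r),\qquad f(r_0)=0,\qquad f'=\tfrac\kappa2+\gamma,\\
\gamma:=\gamma_1-\eta r^{-2/3}\log r,\qquad\gamma_1:=\frac\eta{1+(r/s)^{2/3}}.
\end{gather*}
We shall take $\delta$ small, then $\eta$ small compared with $\delta^2$, and then $r_0\geq1/\delta$ large. The constants $c,C$ below do not depend on these parameters or on $s\geq1$. A direct calculation gives
\begin{equation}\label{ode}
r\gamma'+\tfrac23\gamma=\tfrac2{3\eta}\gamma_1^2-\eta r^{-2/3}.
\end{equation}

For fixed $s$ we have $F\leq\kappa r-3\eta r^{1/3}\log r+O(r^{1/3})$. Hence $u:=e^F\chi\psi\in L^2$ by Lemma \ref{upper}. On the unbounded part of $\supp\nabla\chi$ we have
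$$F/r\leq\tfrac\kappa2(1+\cos(\delta/2))+\eta<\kappa,$$
so $\|h\|$ is bounded uniformly in $s$.

Put $v:=(2f'/r)^{1/2}u$ and $\varkappa:=\gamma_1^2+\vartheta^4+r^{-1}$. With $\hat x:=x/r$ we have $F''=(f'/r)(1-\hat x\otimes\hat x)+\gamma'\hat x\otimes\hat x$, and therefore
\begin{align*}
\frac r{2f'}\,4F''(\nabla F,\nabla F)&=\frac{\kappa^2}2\sin^2\vartheta+\frac{2r\gamma'}{f'}\Big(f'+\frac\kappa2\cos\vartheta\Big)^2\\
&=\frac{\kappa^2}2\vartheta^2+4\kappa r\gamma'+O(\varkappa),\\
q:=|\nabla F|^2-\kappa^2&=2\kappa\gamma-\frac{\kappa^2}4\vartheta^2+O(\varkappa).
\end{align*}
Since $\omega$ has no $z$-component, $-2\nabla F\cdot\nabla V=-(2f'/r)\,z\cdot\nabla V_{m+1}+O(r^{-2})$. Thus \eqref{carl} implies
\begin{equation}\label{c1}
\begin{split}
\|h\|^2\geq{}&\|\mathcal S_Fu\|^2+\|\mathcal A_Fu\|^2+\mathcal M_K(v)-C\|\partial_rv\|^2\\
&+\int\Big(\frac{\kappa^2}2\vartheta^2+4\kappa r\gamma'-C\varkappa\Big)|v|^2dx.
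\end{split}
\end{equation}

We first estimate $\partial_rv$. With $x^\perp:=x-(\omega\cdot x)\omega$ we have
$$\nabla F=\Big(f'+\frac\kappa{2\cos\vartheta}\Big)\hat x-\frac\kappa{2r\cos\vartheta}\,x^\perp.$$
On $\supp\chi$ we have $|x^\perp|\leq\delta r$ and $\jp z\leq2\delta r$. It follows that
\begin{equation}\label{c2}
\|\partial_rv\|^2\leq Cr_0^{-1}\|\mathcal A_Fu\|^2+C\delta^2\tilde{\mathcal N}(v)+C\|r^{-1}v\|^2.
\end{equation}

Next we estimate $\mathcal M_K(v)$. We have $(K-\tau)v=qv+e$ with $e:=\mathcal S_Fv-Iv$. By \eqref{grad},
$$\|r^{1/2}e\|\leq C\big(\|\mathcal S_Fu\|+\|r^{-1/2}v\|+\|h\|\big).$$
For fixed $y$ with $|y|\geq r_0/2$ we have $|\nabla_zq|\leq C/|y|$ for all $z$. Hence
$$|2\re(qv,Tv)|=|(v,[q,T]v)|\leq C\|r^{-1/2}v\|^2.$$
Since $T$ commutes with $|y|$, we also have $|(e,v)|+|(e,Tv)|\leq C\|r^{1/2}e\|\,\|r^{-1/2}v\|$. Finally, $\|e\|^2\leq r_0^{-1}\|r^{1/2}e\|^2$ and $q^2\leq C\varkappa$. For large $r_0$, \eqref{full} therefore gives
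\begin{equation}\label{c3}
\mathcal M_K(v)\geq c\,\tilde{\mathcal N}(v)+\int\big(\tfrac43q-C\varkappa\big)|v|^2dx-\tfrac12\|\mathcal S_Fu\|^2-C\|h\|^2.
\end{equation}

Inserting \eqref{c2} and \eqref{c3} into \eqref{c1} and using \eqref{ode}, we arrive at
$$C\|h\|^2\geq\int\Big(\frac c{\jp z}+\frac{\kappa^2}6\vartheta^2+\frac{8\kappa}{3\eta}\gamma_1^2-4\kappa\eta r^{-2/3}-C\varkappa\Big)|v|^2dx.$$
Since $|z|\leq r\vartheta$, we have $\jp z^{-1}+\vartheta^2\geq cr^{-2/3}$. With our choice of parameters the bracket is thus at least $cr^{-2/3}$. Hence $\|r^{-5/6}u\|$ is bounded uniformly in $s$.

As $s\to\infty$, $F$ increases to $\frac\kappa2(\omega\cdot x+r)+\eta r+O(r^{1/3}\log r)$. This exceeds $(\kappa+\eta/2)r$ far out in a cone around $\omega$. Therefore $\omega\notin\Gamma$, a contradiction.
\end{proof}

\section{The amplitude of the closed channel}\label{s8}
In this section we prove Theorem \ref{main}. By Proposition \ref{k1} we can use section \ref{s5} with $k=1$, $\omega_0=0$, $\kappa_0=\kappa$ and $t=|x_1|$. Changing $\chi$ on a bounded set, we may assume that $t\geq t_0$ on $\supp\chi$, with $t_0$ large.

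\begin{proof}[Proof of Theorem \ref{main} (1)]
By Proposition \ref{ion}, $\tau$ is an eigenvalue of $H_{N-1}$. Define
$$a(t):=t^{1-\nu}e^{\kappa t}(\chi\psi)(t\,\cdot,\cdot)\in\mathcal K,\qquad\mu(t):=\kappa-\nu/t,$$
so that $\mu\geq\kappa/2$ for $t\geq t_0$. We write $|\cdot|$ for the norm of $\mathcal K$, $\|\cdot\|$ for that of $L^2(dt;\mathcal K)$, and $\Lambda:=-\Delta_{\mathbb S^2}$.

On $\supp\chi$ we have $V-V_{N-1}(z)=-2\kappa\nu/t+O(\jp zt^{-2})$. The eigenvalue equation becomes
\begin{equation}\label{aeq}
a''-2\mu a'-t^{-2}\Lambda a-(H_{N-1}-\tau)a=b,\qquad|b|\leq Ct^{-2}|\jp za|+b_0.
\end{equation}
By \eqref{source}, $e^{ct}b_0\in L^2$ for some $c>0$. Proposition \ref{ion} with $\delta=1/2$ now shows that, for small $\eta$, $\varphi\in\Phi(\eta)$ and $\sigma\in\{-1,0\}$,
\begin{equation}\label{red}
\|t^\sigma e^\varphi\jp za\|+\|t^{\sigma+2}e^\varphi b\|\leq C\|t^\sigma e^\varphi\Pi a\|+C.
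\end{equation}
The case $\eta_1=0$ follows by monotone convergence.

We use an energy functional of the kind introduced by Kato \cite{Ka}. Let $\Pi_-$ be the spectral projection of $H_{N-1}$ for $(-\infty,\tau]$. Then $Y:=(\tau-H_{N-1})\Pi_-$ is bounded and nonnegative. For $u=e^\varphi\Pi a$ or $u=e^\varphi\Pi_-a$ we set
$$\mathcal J:=t^2|u'|^2+t^2((W+Y)u,u)-(\Lambda u,u),\qquad W:=2\mu\varphi'+\varphi'^2-\varphi''.$$
If $\varphi'\geq0$, then \eqref{aeq} gives
\begin{equation}\label{energy}
\begin{split}
\mathcal J'&=(4(\mu+\varphi')t^2+2t)|u'|^2+(t^2W)'|u|^2+2t(Yu,u)+2t^2\re(e^\varphi b,u')\\
&\geq\kappa t^2|u'|^2+(t^2W)'|u|^2-Ct^2e^{2\varphi}|b|^2.
\end{split}
\end{equation}

(i) We show that $\Pi a$ converges. Take $\varphi=0$ and $u=\Pi a$, so that $\mathcal J\leq t^2|u'|^2$. Multiply \eqref{energy} by $e^{-2\eta_1t}$, with $\eta_1>0$ small, and integrate. All integrals are finite by the definition of $\kappa$. Using \eqref{red} and Hardy's inequality we get
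$$\|te^{-\eta_1t}u'\|\leq C\|te^{-\eta_1t}b\|\leq C\|t^{-1}e^{-\eta_1t}u\|+C\leq C\|e^{-\eta_1t}u'\|+C,$$
uniformly in $\eta_1$. The contribution of large $t$ to the last norm is absorbed by the left-hand side. Letting $\eta_1\to0$ and using \eqref{red} again, we obtain
\begin{equation}\label{finite}
\|t\,\Pi a'\|+\|tb\|+\|t^{-1}\jp za\|<\infty.
\end{equation}
In particular $\Pi a'$ is integrable, and $A:=\lim_{t\to\infty}\Pi a(t)$ exists.

(ii) We show that $a(t)\to A$. Since $\Pi a$ is bounded, \eqref{red} gives $\|e^{-\eta_1t}a\|^2\leq C/\eta_1$. As $\delta$ in \eqref{dom} is arbitrary, it follows that
$$\eta_1\int e^{-2\eta_1t}\big(|a'|^2+|(1-\Pi)a|^2\big)dt\to0\qquad(\eta_1\to0).$$
Hence there are $t_i\to\infty$ with $a'(t_i)\to0$ and $a(t_i)\to A$.

Take $\varphi=0$ and $u=\Pi_-a$. Then
$$(t^{-2}\mathcal J)'=4\mu|u'|^2+2t^{-3}(\Lambda u,u)+2\re(b,u')\geq-C|b|^2.$$
Since $YA=0$, we have $\limsup t_i^{-2}\mathcal J(t_i)\leq0$. Therefore $\mathcal J(t)\leq Ct^2\int_t^\infty|b|^2\leq C$. Now \eqref{energy} gives $\|tu'\|<\infty$. Thus $\Pi_-a$ converges, and its limit is $A$.

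The function $n:=|(1-\Pi_-)a|^2$ satisfies $n''-2\mu n'\geq-2|a||b|$, and $|a||b|\in L^1$ by \eqref{finite}. We multiply by the integrating factor $t^{2\nu}e^{-2\kappa t}$, whose product with $n'$ is integrable. This gives
$$n'(t)\leq2\int_t^\infty e^{-\kappa(t'-t)}|a||b|\,dt'.$$
The right-hand side is integrable and $n(t_i)\to0$, so $n(t)\to0$. Hence $a(t)\to A$.

For large $t$ we have $|x|\geq(1+c)t$ on $\supp(1-\chi)$. By the trace theorem,
\begin{equation}\label{out}
|((1-\chi)\psi)(t\,\cdot,\cdot)|=O(e^{-(\kappa+c')t})
\end{equation}
with $c'>0$, and the same holds for the $t$-derivative. This proves the convergence in (1).

(iii) We show that $A\neq0$. Suppose that $A=0$. For functions vanishing at infinity we have Hardy's inequality $\|u\|\leq2\|tu'\|$, so $\|\Pi a\|<\infty$. Take $u=e^\varphi\Pi a$ with $\eta_1=0$ and $\eta_2=\eta$ in \eqref{phi}. For fixed $s$, both $\varphi$ and $t\varphi'$ are bounded, and $t^2W=O(t^{1/2})$. Hence $\|u\|+\|tu'\|<\infty$ and $\liminf_{t\to\infty}\mathcal J\leq0$.

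From $(t^2\varphi')'\geq t\varphi'/2$ and $t|\varphi''|+t^2|\varphi'''|\leq C\varphi'$ we obtain
$$(t^2W)'\geq(\kappa t-C\eta t-C)\varphi'\geq0\qquad(t\geq t_0),$$
provided $\eta$ is small. Integrating \eqref{energy} and using \eqref{red}, we find
$$\|u\|\leq2\|tu'\|\leq C\|te^\varphi b\|\leq C\|t^{-1}u\|+C$$
uniformly in $s$. Therefore $\|u\|\leq C$, and $\|e^\varphi a\|\leq C$ by \eqref{red}. Letting $s\to\infty$ gives $\|e^{\eta t}a\|<\infty$, contrary to $S_1\subset\Gamma$. The statements about the density follow by integration in $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
We have
$$(-\partial_t^2+\kappa^2-2\kappa\nu/t)\,t^{-\nu}e^{\kappa t}=O(t^{-2-\nu}e^{\kappa t}).$$
Hence in the region where $\chi_1=1$,
$$|(H-E)v_g|\leq C\jp z\,t^{-3-\nu}e^{\kappa t}(|g|+|\Lambda g|)$$
pointwise. The product with $\chi\psi$ is integrable by \eqref{finite}. Where $|z|\geq ct$, $\psi$ decays at a rate larger than $\kappa$ in $t$. This proves absolute convergence.

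Since $(H-E)\psi=0$, Green's formula on $\{t<t_i\}$ gives
$$-\int_{t<t_i}\psi\,\overline{(H-E)v_g}\,dx=2\mu(t_i)(a(t_i),g)_{\mathcal K}-(a'(t_i),g)_{\mathcal K}+o(1).$$
The right-hand side tends to $2\kappa(A,g)_{\mathcal K}$.
\end{proof}

\section{Genericity and the exponential rate}\label{s9}
In this last section we prove Theorems \ref{generic} and \ref{rate}. We keep the notation $t$, $\Lambda$ and $|\cdot|$ of section \ref{s8}, but do not use Assumption \ref{ass}.

\begin{proof}[Proof of Theorem \ref{generic}]
Fix $0\leq j<j'\leq N$ and $L\in\mathbb N$. Let $\mathcal D$ be the set of $U_0$ for which $H_j$ and $H_{j'}$ have a common eigenvalue $e\in[-L,L]$, with normalized eigenfunctions $\phi,\phi'$ each having mass at least $1-1/(2N)$ in the ball of radius $L$. By weak compactness in $H^2$ and Rellich's theorem, $\mathcal D$ is closed. We show that it has empty interior.

Take $\beta\in C_0^\infty(\R^3)$ with $0\leq\beta\leq1$ and $\beta(\xi)=1$ for $|\xi|\leq L$. Suppose that $U_0+\theta\beta\in\mathcal D$ for uncountably many $\theta$, and choose $e_\theta,\phi_\theta,\phi'_\theta$ accordingly. By separability there are distinct $\theta_i\to\theta$ with $\phi_{\theta_i}\to\phi_\theta$ and $\phi'_{\theta_i}\to\phi'_\theta$ in $L^2$. We have
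$$(e_{\theta_i}-e_\theta)(\phi_{\theta_i},\phi_\theta)=(\theta_i-\theta)\Big(\phi_{\theta_i},\sum_{l\leq j}\beta(x_l)\phi_\theta\Big).$$
Thus $(e_{\theta_i}-e_\theta)/(\theta_i-\theta)$ has a limit which is at most $j$. The same identity for $\phi'$ shows that the limit is at least $j'-1/2$, a contradiction.

By Baire's theorem, no two of $H_0,\dots,H_N$ have a common eigenvalue for $U_0$ in a dense $G_\delta$ set. For such $U_0$ condition (a) holds. Also $E$ is not a threshold, so $\kappa>0$.

For an atom, $H_1$ has only negative eigenvalues, which proves the claim for $N=2$. For $N=3$ we rescale so that the nuclear charge is $1$ and the repulsion is $Z^{-1}|x_1-x_2|^{-1}$. The eigenvalues of $H_0$ and $H_1$ then form a countable set independent of $Z$. Suppose that one of them is an eigenvalue of $H_2$ for two different values of $Z$. Then the two eigenfunctions, multiplied by $|x_1-x_2|^{-1/2}$, are nonzero and orthogonal in $L^2$. Hence this can happen only for countably many $Z$.
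\end{proof}

\begin{proof}[Proof of Theorem \ref{rate}]
Put $w(t):=t(\chi_1\psi)(t\,\cdot,\cdot)$. By the trace theorem its norm in $H^{3/2}(\mathbb S^2\times\R^{3N-3})$ is $O(e^{-\alpha t})$ for all $\alpha<\kappa$. Together with \eqref{out}, which holds for $\chi_1$ by the same argument, this gives the upper bound.

Suppose that the lower bound fails. Then there are a small $\delta>0$ and $t_i\to\infty$ with $|w(t_i)|\leq e^{-(\kappa+6\delta)t_i}$. By interpolation,
\begin{equation}\label{small}
\|w(t_i)\|_{H^1}\leq Ce^{-(\kappa+\delta)t_i}.
\end{equation}
The equation for $w$ is
$$w''=\mathcal L(t)w+h,\qquad\mathcal L(t):=t^{-2}\Lambda+H_{N-1}-E+I(t).$$
Here $I$ is $V-V_{N-1}(z)$ multiplied by a cutoff slightly wider than $\chi_1$, so that $I=O(t^{-1})$ and $\partial_tI=O(t^{-2})$. For small $\delta$ we have $\|e^{(\kappa+\delta)t}h\|<\infty$.

For $\alpha\in\{\kappa/2,\kappa+\delta\}$ set $f:=\alpha t-2\sqrt t$, $u:=e^fw$ and
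$$\mathcal J_\alpha:=|u'|^2+(f'^2-f'')|u|^2-(\mathcal Lu,u).$$
Since $\mathcal L'\leq Ct^{-2}$, for large $t$ we have
\begin{align*}
\mathcal J_\alpha'&=4f'|u'|^2+(f'^2-f'')'|u|^2-(\mathcal L'u,u)+2\re(e^fh,u')\\
&\geq ct^{-3/2}|u|^2-Ce^{2f}|h|^2.
\end{align*}
For $\alpha=\kappa/2$ the function $\mathcal J_\alpha$ is integrable, so $\mathcal J_\alpha(t_i)\leq C\int_{t_i}^\infty e^{2f}|h|^2dt$. With \eqref{small} this gives $|w'(t_i)|\leq Ce^{-(\kappa+\delta)t_i}$.

For $\alpha=\kappa+\delta$ it now follows that $\mathcal J_\alpha(t_i)\leq C$. Integrating the differential inequality up to $t_i$ and letting $i\to\infty$, we obtain $\|e^{(\kappa+\delta/2)t}w\|<\infty$. This is impossible, because $S_1\subset S_k\subset\Gamma$ by Proposition \ref{sphere}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AHHM} R. Ahlrichs, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and J. D. Morgan III, Bounds on the decay of electron densities with screening, Phys. Rev. A 23 (1981), 2106.
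\bibitem{AvB} C.-O. Almbladh and U. von Barth, Exact results for the charge and spin densities, exchange-correlation potentials, and density-functional eigenvalues, Phys. Rev. B 31 (1985), 3231.
\bibitem{As} S. Ashida, Scattering matrices and generalized Fourier transforms in long-range $N$-body problems, arXiv preprint, November 2018.
\bibitem{CHH} J. M. Combes, M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Asymptotics of atomic ground states: the relation between the ground state of helium and the ground state of He$^+$, J. Math. Phys. 22 (1981), 1299.
\bibitem{CT} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, Comm. Math. Phys. 34 (1973), 251--270.
\bibitem{De} J. Derezi\'nski, Asymptotic completeness of long-range $N$-body quantum systems, Ann. of Math. 138 (1993), 427--476.
\bibitem{FHHS} S. Fournais, M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof and T. \O stergaard S\o rensen, Positivity and lower bounds to the decay of the atomic one-electron density, arXiv:math-ph/0608022.
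\bibitem{FS} S. Fournais and E. Skibsted, Zero energy asymptotics of the resolvent for a class of slowly decaying potentials, Math. Z. 248 (2004), 593--633.
\bibitem{FH} R. Froese and I. Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, Comm. Math. Phys. 87 (1982), 429--447.
\bibitem{FH2} R. Froese and I. Herbst, A new proof of the Mourre estimate, Duke Math. J. 49 (1982), 1075--1085.
\bibitem{Go1} Y. Goto, Asymptotics of ground states for helium-like and bosonic atoms in a two-cluster region, arXiv:2609.08257.
\bibitem{Go2} Y. Goto, Exponential lower bounds for the spherically averaged density of atoms, arXiv:2611.17969.
\bibitem{Gr} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, Comm. Math. Phys. 132 (1990), 73--101.
\bibitem{HH} M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, ``Schr\"odinger inequalities'' and asymptotic behavior of the electron density of atoms and molecules, Phys. Rev. A 16 (1977), 1782.
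\bibitem{Ka} T. Kato, Growth properties of solutions of the reduced wave equation with a variable coefficient, Comm. Pure Appl. Math. 12 (1959), 403--425.
\bibitem{KD} J. Katriel and E. R. Davidson, Asymptotic behavior of atomic and molecular wave functions, Proc. Natl. Acad. Sci. USA 77 (1980), 4403--4406.
\bibitem{LPS} M. Levy, J. P. Perdew and V. Sahni, Exact differential equation for the density and ionization energy of a many-particle system, Phys. Rev. A 30 (1984), 2745.
\bibitem{LS} E. H. Lieb and B. Simon, Pointwise bounds on eigenfunctions and wave packets in $N$-body quantum systems VI. Asymptotics in the two-cluster region, Adv. Appl. Math. 1 (1980), 324--343.
\bibitem{MPL} M. M. Morrell, R. G. Parr and M. Levy, Calculation of ionization potentials from density matrices and natural functions, and the long-range behavior of natural orbitals and electron density, J. Chem. Phys. 62 (1975), 549.
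\bibitem{PSS} P. Perry, I. M. Sigal and B. Simon, Spectral analysis of $N$-body Schr\"odinger operators, Ann. of Math. 114 (1981), 519--567.
\bibitem{Po} C.-C. Poon, Unique continuation for parabolic equations, Comm. Partial Differential Equations 21 (1996), 521--539.
\bibitem{SW} E. Skibsted and X. P. Wang, Spectral analysis of $N$-body Schr\"odinger operators at two-cluster thresholds, arXiv:2304.11904.
\end{thebibliography}
\end{document}
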